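\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\Gamma}
\newcommand{\Prob}{\mathbb{P}}
\DeclareMathOperator{\diam}{diam}

\title{An a-T-menable Tarski monster with the fixed point property on $\ell_p$ for all $p\neq 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an infinite, finitely generated, a-T-menable group whose affine isometric actions on $\ell_p$ have fixed points for every $p\ne2$. Thus the characterization of a-T-menability by actions on $L_p[0,1]$ has no counterpart for these sequence spaces. The group is simple and all of its proper subgroups are cyclic.
\end{abstract}

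An action of a discrete group $\G$ by affine isometries of a real normed space $V$ can be written as $g\cdot v=\pi(g)v+b(g)$. Here $\pi$ is a representation by linear isometries and $b(gh)=b(g)+\pi(g)b(h)$. We call the action \emph{proper} if each set $\{g:\|b(g)\|\le R\}$ is finite. At the other extreme, $\G$ has the \emph{fixed point property} on $V$ if all such actions have a fixed point. We use the same words for $\ell_p$ with $0<p<1$.

\begin{defn}[Gromov \cite{Gr}]
A countable group is \emph{a-T-menable} if it acts properly by affine isometries on a Hilbert space.
\end{defn}

Nowak \cite{No} proved that the same groups are obtained if the Hilbert space is replaced by $L_p[0,1]$, for any $1<p<2$. An a-T-menable group in fact acts properly on $L_p[0,1]$ for all $1\le p<\infty$, see \cite{CDH,MS}. For large $p$ there are further groups with proper actions, including all hyperbolic groups \cite{Yu}.

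Gromov's problem \cite[6.D$_3$]{Gr}, as recalled in \cite{No}, concerns sequence spaces: for which $p$ does a given group act properly on $\ell_p$? Nowak showed that for $p<2$ the group has to be a-T-menable. The converse holds, for every $p$, for amenable groups and for groups acting properly on CAT(0) cube complexes. Rigidity on $\ell_p$ has since been studied by Bekka and Olivier \cite{BO} and by Czuro\'n \cite{Cz}. The closest example that we know is due to Cornulier \cite{Co}: the a-T-menable group $\mathrm{SL}_2(\Z[\sqrt2])$ has bounded orbits on every CAT(0) cube complex. We know of no earlier example of an infinite discrete a-T-menable group with the fixed point property on even one space $\ell_p$.

We show that the converse fails for all $p\neq2$ at once, and that it fails for a group of the following kind.

\begin{defn}
A \emph{torsion-free Tarski monster} is a non-abelian simple group whose non-trivial proper subgroups are all infinite cyclic.
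\end{defn}

Such groups were discovered by Olshanskii \cite{Ol79}. Every non-cyclic torsion-free hyperbolic group has one as a quotient \cite{Ol93}, so some of them have property (T). To our knowledge none was known to be a-T-menable.

\begin{thm}\label{main}
There is a non-amenable, two-generated, torsion-free Tarski monster $\G$ such that:
\begin{enumerate}
\item $\G$ is a-T-menable, and so acts properly on $L_p[0,1]$ for every $1\le p<\infty$;
\item $\G$ has the fixed point property on $\ell_p$ for every $0<p<\infty$, $p\ne2$;
\item $\G$ has the fixed point property on every infinite-dimensional Banach space of finite cotype that has a $1$-symmetric basis and is not isometric to $\ell_2$.
\end{enumerate}
\end{thm}

The set of exponents in Gromov's problem can therefore be the single point $\{2\}$. By (3), the only symmetric sequence space of finite cotype that characterizes a-T-menability is $\ell_2$ itself. By (1) and the theorem of Higson and Kasparov \cite{HK}, $\G$ is a Tarski monster satisfying the Baum--Connes conjecture with coefficients.

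The group is a limit of small cancellation quotients of hyperbolic groups, as in \cite{Ol93}. We carry a space with measured walls \cite{CMV} through all these quotients. Continuing a wall across a relator to a distant point of that relator is Wise's method \cite{Wi}. It was used for infinite presentations in \cite{AO} and for quotients of cubulated groups in \cite{FW}. The walls of those constructions have large stabilizers, and so cannot survive in a Tarski monster. Our main new step is to continue each wall in one of two ways, chosen at random so that no wall can follow a periodic geodesic for long. This leaves room for new relators in every non-cyclic subgroup.

\section{Proofs}

A countable group is a-T-menable if and only if it carries a conditionally negative definite function tending to infinity \cite{BCV}. We will obtain such a function as a limit of wall metrics.

Let $F$ be the free group on $S=\{s_1,s_2\}$. A quotient $G$ of $F$ comes with a Cayley graph, a word length $|\cdot|$, a metric $d$ and balls $B_T$ about $1$. Put $\tau(g)=\lim_j|g^j|/j$. Let $\rho(G)$ be the norm on $\ell_2(G)$ of $M=\frac14\sum_{s\in S}(s+s^{-1})$. By Kesten's results, $\rho(F)=\sqrt3/2$, and $G$ is non-amenable exactly when $\rho(G)<1$.

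Up to and including Proposition \ref{walls}, $G$ is a non-cyclic, torsion-free, hyperbolic quotient of $F$. If $1\ne g\in G$, then $\tau(g)>0$, and all non-trivial powers of $g$ have the same centralizer, which is cyclic. An \emph{axis} of $g$ is a geodesic line from its repelling to its attracting point at infinity. Some non-trivial power of $g$ preserves an axis \cite{De}.

Let $A$ be a geodesic line parametrized by length. We write $p_A(x)\in\R$ for the parameter of a point of $A$ nearest to $x$, and $d_A(x,y)=|p_A(x)-p_A(y)|$. The following facts are standard. Their errors depend only on the hyperbolicity constant.
\begin{itemize}
\item[(H1)] We have $d_A(x,y)-O(1)\le d(x,y)\le d(x,A)+d_A(x,y)+d(y,A)$. If $d_A(x,y)$ exceeds a constant, the second inequality is an equality up to $O(1)$, and every geodesic $[x,y]$ \emph{follows} $A$ from $p_A(x)$ to $p_A(y)$. This means that a subsegment lies at Hausdorff distance $O(1)$ from that part of $A$, while the two remaining parts project within $O(1)$ of $p_A(x)$ and $p_A(y)$.
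\item[(H2)] If $B$ is another geodesic line, then either $p_A(x)$ is within $O(1)$ of $p_A(B)$, or $p_B(x)$ is within $O(1)$ of $p_B(A)$.
\item[(H3)] If $A$ is an axis of $g$, then for all $j\in\Z$ we have $p_A(g^jx)=p_A(x)+j\tau(g)+O(1)$ and $d(g^jx,A)=d(x,A)+O(1)$.
\end{itemize}

A \emph{wall} is a non-empty set $W$ of edges which every closed path traverses an even number of times. It \emph{separates} $x$ from $y$ if a path between them traverses it an odd number of times. The endpoints of its edges are said to lie on $W$.

\begin{defn}
A \emph{wall system} on $G$ consists of a non-atomic, $\sigma$-finite, standard measure space $(\Omega,\mu)$, a measure preserving action of $G$ on it, and a measurable equivariant family of walls $W_\omega$, $\omega\in\Omega$, such that:
\begin{itemize}
\item[(W1)] $\mu\{\omega:e\in W_\omega\}=1$ for every edge $e$;
\item[(W2)] the walls $W_\omega$ are quasiconvex with a common constant;
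\item[(W3)] $\sup_\omega\diam p_A(W_\omega)<\infty$ whenever $A$ is an axis of a non-trivial element;
\item[(W4)] for some $\kappa>0$, the function $\psi(g)=\mu\{\omega:W_\omega\text{ separates }1\text{ from }g\}$ satisfies $\psi(g)\ge\kappa|g|$.
\end{itemize}
\end{defn}

We also refer to the points of $\Omega$ as walls. By (W1), $\psi(g)\le|g|$. If $f_g$ is the indicator of the set of walls separating $1$ from $g$, then $\psi(g^{-1}h)=\|f_g-f_h\|_2^2$. Hence $\psi$ is conditionally negative definite. The group $F$ has a wall system: take the product of its set of edges with $[0,1]$, and put $W_{(e,t)}=\{e\}$.

The first lemma supplies the random choices that will preserve (W3). Its proof is an augmenting path argument of the kind used in \cite{LN}.

\begin{lem}\label{colour}
Let $\Lambda$ be a countable torsion-free group. There are integers $n(g)$, for $g\neq1$, and a left-invariant random colouring $\chi:\Lambda\to\{0,1\}$ with $\Prob(\chi(1)=0)=\frac12$, such that no progression $h,hg,\dots,hg^{n(g)}$ is monochromatic.
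\end{lem}

\begin{proof}
Enumerate $\Lambda\setminus\{1\}$ as $g_1,g_2,\dots$ and put $n_k=2^{k+2}$. Cut every coset $h\langle g_k\rangle$ into \emph{$k$-blocks} of $n_k$ consecutive elements, with independent uniformly random phases. An \emph{assignment} sends some elements of $\Lambda$ to blocks containing them, with at most two elements sent to each block.

The invariant probability measures on pairs (system of blocks, assignment) form a non-empty compact set. By mass transport, $1$ is assigned to its $k$-block with probability at most $2/n_k$. So the probability that $1$ is assigned is a continuous function on this set. Choose a measure maximizing it.

Start from a block with fewer than two assigned elements, and repeatedly move to an element of the current block and then to the block to which that element is assigned. Let $Y$ be the union of all blocks that can be reached in this way, the starting blocks included. If $Y$ contains an unassigned element, reassigning along a shortest path to it makes one more element assigned. Suppose that this happens with positive probability. Among such paths with suitably bounded length and block sizes, independent random labels select an invariant disjoint family of positive density. Reassigning along these paths contradicts maximality.

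Thus every element of $Y$ is assigned to a block contained in $Y$. Mass transport gives
\[
\Prob(1\in Y)\le\sum_k\frac2{n_k}\Prob(1\in Y)=\frac12\Prob(1\in Y).
\]
So $Y$ is almost surely empty, and every block receives two elements. Colour these two by $0$ and $1$ in random order, and colour the unassigned elements by fair coins. We may take $n(g_k)=2n_k$.
\end{proof}

Condition (W3) lets us find free subgroups that no wall follows.

\begin{lem}\label{free}
Let $G$ carry a wall system and let $H\le G$ be non-cyclic. Then $H$ contains a free subgroup $E$ of rank two, quasiconvex and malnormal in $G$, such that for every $D$ the sets $\{x\in E:d(x,W_\omega)\le D\}$ have uniformly bounded diameters.
\end{lem}

\begin{proof}
By a theorem of Kapovich \cite{Ka}, every non-cyclic subgroup of $G$ contains a free group of rank two which is quasiconvex and malnormal in $G$. Let $\langle a,a'\rangle\le H$ be such a group. Reduced words in $a^n$ and $(a')^n$ label quasigeodesics with constants independent of $n$.

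Suppose that a wall comes within $D$ of both ends of such a path, and that the path is long enough in terms of $D$ and $n$. By (W2), a whole subpath labelled $a^{\pm n}$ or $(a')^{\pm n}$ lies within a distance of the wall that depends on neither $D$ nor $n$. For large $n$ this contradicts (W3). Now apply Kapovich's theorem to $\langle a^n,(a')^n\rangle$.
\end{proof}

Fix a wall system on $G$, a subgroup $E$ as in Lemma \ref{free}, and a basis $a_1,a_2$ of $E$. We define a quotient of $G$ depending on an integer $m$, which is always assumed to be large. Constants, including those in $O(\cdot)$, may depend on the fixed data but not on $m$.

Let $U$ be the set of the $2^m$ positive words in $a_1,a_2$ that have length $m+1$ and end in $a_1$. For $(s,u)\in S\times U$ choose a positive word $w_{s,u}$ of length $m^2$ ending in $a_2$, so that no word of length $10m$ occurs twice as a subword in this collection. A random choice works: there are at most $(2^{m+1}m^2)^2$ pairs of positions, and each gives a coincidence with probability at most $2^{1-10m}$. Put
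\[
r_{s,u}=u\,w_{s,u}\,u^{-1}s^{-1}.
\]
Let $N$ be the normal closure of these relators, and let $g\mapsto\bar g$ be the map onto $\bar G=G/N$. Note that $E$ maps onto $\bar G$.

Fix an axis $A_r$ of each relator $r$ and a representative $g$ of each coset $g\langle r\rangle$. We call $A=gA_r$ a \emph{relator axis}, and write $r_A=grg^{-1}$ and $\ell_A=\tau(r)$. Relator axes are indexed by the pairs $(r,g\langle r\rangle)$. The action of $G$ on these pairs agrees with its action on the lines up to Hausdorff distance $O(1)$.

\begin{lem}\label{pieces}
The numbers $\ell_A$ lie between two positive multiples of $m^2$. For distinct relator axes $A,B$ and every $\omega\in\Omega$,
\[
\diam p_A(B)=O(m),\qquad \diam p_A(W_\omega)=O(m).
\]
Moreover, for $r=r_{s,u}$ we have $\tau(r)=|w_{s,u}|+O(m)$, and the points $1$, $u$, $uw_{s,u}$ lie within $O(m)$ of $A_r$.
\end{lem}

\begin{proof}
Call the geodesics $g[1,w_{s,u}]$, indexed by the triples $(g,s,u)$, \emph{tracks}. Since $E$ is quasiconvex, a track has length comparable to $m^2$ and stays within $O(1)$ of the corresponding path in $gE$.

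Two distinct tracks can stay within $O(1)$ of each other only for a length $O(m)$. If their cosets differ, malnormality and quasiconvexity bound this length by a constant. If the cosets agree, the two paths share a subpath of comparable length in the Cayley tree of that coset. They traverse it in the same direction because the words are positive, so it has fewer than $10m$ letters.

Write $r=r_{s,u}$ and $w=w_{s,u}$. The track from $r^ju$ to $r^juw$ ends within $O(m)$ of $r^{j+1}u$. So consecutive points of the sequence $r^ju$ are at distance $|w|+O(m)$, and the Gromov products at these points are $O(m)$. By the local-to-global principle they lie, in order, within $O(m)$ of $A_r$, and $\tau(r)=|w|+O(m)$.

Thus each relator axis runs within $O(1)$ of a succession of tracks, with gaps of length $O(m)$. No track belongs to two relator axes, so (H1) gives the bound on $p_A(B)$. If $p_A(W_\omega)$ has large diameter, then by (H1) and (W2) the corresponding part of $A$ is within $O(1)$ of $W_\omega$. Lemma \ref{free} now gives the remaining bound.
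\end{proof}

The first two estimates of Lemma \ref{pieces} say that shortest words for the conjugacy classes of the relators satisfy Olshanskii's small cancellation conditions over $G$, with cancellation parameter tending to $0$. They also show that no relator is a proper power. We use the following consequence of his theory, whose second part is Greendlinger's lemma.

\begin{thm}[{\cite[\S\S6--7]{Ol93}}, see also \cite{De}]\label{sc}
For large $m$ the group $\bar G$ is hyperbolic and torsion-free. If $x\ne y$ and $\bar x=\bar y$, then
\[
d_A(x,y)\ge\ell_A-o(m^2)
\]
for some relator axis $A$. The error is uniform in $x$ and $y$.
\end{thm}

Call a path in $G$ \emph{minimal} if it is a lift of a geodesic of $\bar G$. A minimal path is a geodesic, and any two of its vertices satisfy
\begin{equation}\label{half}
d_A(x,y)\le\tfrac12\ell_A+O(1)
\end{equation}
for every relator axis $A$. Otherwise one of the points $r_A^{\pm1}y$ would be closer to $x$ than $y$ is, by (H1) and (H3).

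For fixed $s\in S$, let $z_{u,i}$ be the product of $u$ and the first $i$ letters of $w_{s,u}$. Part (2) of the next lemma goes back to Champetier \cite{Ch} in the case of a free group.

\begin{lem}\label{quotient}
Fix $1\ne g\in G$ and $\varepsilon>0$. For large $m$:
\begin{enumerate}
\item $|\bar g^j|=|g^j|$ for all $j$, and the centralizer of $g$ maps onto that of $\bar g$;
\item $\rho(\bar G)\le\rho(G)+\varepsilon$;
\item for each $s\in S$ and $0\le i<m^2$, the elements $\bar z_{u,i}$, $u\in U$, are distinct.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Once $\ell_A>\tau(g)$, the relator axes $A$ and $gA$ are distinct. If $A$ follows an axis of $g$ for some length, then $A$ and $gA$ follow each other for that length minus $O(1)$. By Lemma \ref{pieces} this length is $O(m)$. Hence $d_A(x,xg^j)=O(m)$ for all $A$, $x$ and $j$.

Let $[1,t]$ be minimal. If $\bar t=\bar g^j$, then $d_A(t,g^j)\le\frac12\ell_A+O(m)$ for all $A$, so $t=g^j$ by Theorem \ref{sc}. Suppose instead that $\bar t$ commutes with $\bar g$, and take $j$ very large in terms of $|t|$ and $m$. No relator axis passes near both $[1,t]$ and $g^j[1,t]$. So for each $A$ one of $d_A(1,t)$ and $d_A(g^j,g^jt)$ is $O(1)$. Passing through the points $g^jt,g^j,1,t,tg^j$ gives $d_A(g^jt,tg^j)\le\frac12\ell_A+O(m)$. Hence $t$ commutes with $g^j$, and therefore with $g$.

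(2) Represent each element of $\bar G$ by its lexicographically first geodesic word. These words are closed under taking prefixes, and they define a transversal $\Sigma\subset G$ of $N$. We claim that there is a constant $K$ such that, for each fixed $T$ and all large $m$, every ball of radius $T$ meets at most $K$ of the sets $h\Sigma$, $h\in N$.

Suppose that the ball about $y$ meets $h_0\Sigma,\dots,h_k\Sigma$, with $k\ge1$. Join $h_j$ to the ball by a minimal path $\gamma_j$ in $h_j\Sigma$. These paths are disjoint. For $j\ge1$, Theorem \ref{sc} applied to $h_0,h_j$ gives a relator axis $A_j$. By \eqref{half}, the projections of $h_0$ and $h_j$ to $A_j$ lie on opposite sides of that of $y$, at distance $\frac12\ell_{A_j}+o(m^2)$ from it. So $\gamma_0$ follows each $A_j$ for about half a period, and the stretches belonging to distinct axes overlap in length $O(m)$.

Let $A$ be the axis whose stretch is nearest to $y$. Let $x_+,x_-$ be the two points of $A$ at distance $\frac14\ell_A$ from the projection of $y$, with $x_+$ on the side of $h_0$. Then $\gamma_0$ passes within $O(1)$ of $x_+$. If $A_j=A$, then $\gamma_j$ passes within $O(1)$ of $x_-$. If $A_j\ne A$, then both $\gamma_0$ and $\gamma_j$ pass within $T+O(1)$ of the projection of $y$ to $A_j$, which lies far beyond $x_+$. So $\gamma_j$ passes within $O(1)$ of $x_+$. For large $m$ these distances to $x_\pm$ are bounded in terms of the hyperbolicity constant alone. The claim follows because the paths are disjoint.

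Lift $f\in\ell_2(\bar G)$ to a function supported on $\Sigma$ and convolve it on the right with $M^T$. The result is supported on the $T$-neighbourhood of $\Sigma$, where the map to $\bar G$ is at most $K$-to-one. Hence $\rho(\bar G)^T\le\sqrt K\,\rho(G)^T$. It remains to choose $T$ large.

(3) Put $z_u=z_{u,i}$ if $i\le m^2/2$, and $z_u=r_{s,u}^{-1}z_{u,i}$ otherwise. In the second case $z_u=suv^{-1}$, where $v$ is a suffix of $w_{s,u}$ and $uv^{-1}$ is a reduced word. In either case the $z_u$ are distinct in $G$. By Lemma \ref{pieces} and the quasiconvexity of $E$, both $1$ and $z_u$ lie within $O(m)$ of the axis of $r_{s,u}$, and $|z_u|\le\tau(r_{s,u})-cm^2$ for a constant $c>0$. For all other relator axes, $d_A(1,z_u)=O(m)$. So $d_A(z_u,z_{u'})\le\ell_A-cm^2+O(m)$ for all $A$, and Theorem \ref{sc} applies.
\end{proof}

By (2), $\bar G$ is non-amenable and in particular non-cyclic. The next proposition is the main step.

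\begin{prop}\label{walls}
For large $m$ the group $\bar G$ carries a wall system whose function $\bar\psi$ satisfies
\[
\bar\psi(\bar g)\ge\min\{\psi(g),m\}\qquad\text{whenever }|\bar g|=|g|.
\]
\end{prop}

\begin{proof}
\emph{Step 1: linking walls.} A wall \emph{crosses} a relator axis $A$ if it contains an odd number of its edges. Since walls have bounded projections to $A$, this number is finite, and its parity is the same for any path at bounded distance from $A$ joining its two ends. Hence $G$ permutes the sets $\Omega_A$ of walls crossing $A$ in the same way as it permutes the axes.

The \emph{position} of $\omega\in\Omega_A$ is $p_A(\omega)=\min p_A(W_\omega)$. For an interval $J$, let $\mu_A(J)$ be the measure of the set of walls in $\Omega_A$ with position in $J$. Then
\begin{equation}\label{mass}
\kappa|J|-O(m)\le\mu_A(J)\le|J|+O(m).
\end{equation}
The upper bound follows from (W1) and Lemma \ref{pieces}. For the lower bound use (W4): a wall separating the ends of $J$ crosses $A$ at a position in $J$, unless it contains an edge of $A$ within $O(m)$ of these ends.

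Choose a measurable fundamental domain for $\langle r_A\rangle$ in $\Omega_A$. By (H3), we can take it to consist of the walls with position in $[0,\ell_A]$, up to changes within $O(1)$ of the endpoints. Let $\lambda_A$ be its measure, and map it isomorphically onto $[0,\lambda_A)$ in order of increasing position. Extend this map to a measure isomorphism $\theta_A:\Omega_A\to\R$ with $\theta_A(r_A\omega)=\theta_A(\omega)+\lambda_A$. For $p_A(\omega)\le p_A(\omega')$ we then have
\begin{equation}\label{theta}
\theta_A(\omega')-\theta_A(\omega)=\mu_A\big([p_A(\omega),p_A(\omega')]\big)+O(m).
\end{equation}
We make these choices for the axes $A_r$ and transport them to their translates. Only countably many measure preserving maps are involved below, so null sets can be discarded once and for all.

Let $(\mathcal K,\Prob)$ be the space of colourings of $\bar G$ given by Lemma \ref{colour}, and fix $\chi\in\mathcal K$. Give the axis $gA_r$ the colour $\chi(\bar g)$. We define an involution of the circle $\R/\lambda_A\Z$. If $A$ has colour $0$, it is the half turn. If $A$ has colour $1$, it exchanges the first quarter of the circle with the second, and the third with the fourth, by translations.

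Two walls $\omega,\omega'\in\Omega_A$ are \emph{$A$-linked} if this involution exchanges their images under $\theta_A$ and $|\theta_A(\omega)-\theta_A(\omega')|<\lambda_A$. Each wall in $\Omega_A$ has two such partners, one on either side, and $r_A$ takes one partner to the other. For linked walls,
\begin{equation}\label{angle}
\frac{|\theta_A(\omega)-\theta_A(\omega')|}{\lambda_A}=
\begin{cases}1/2&\text{if $A$ has colour }0,\\ 1/4\text{ or }3/4&\text{if $A$ has colour }1.\end{cases}
\end{equation}
By \eqref{mass} and \eqref{theta}, there is a constant $\eta>0$ such that linked walls satisfy
\begin{equation}\label{gap}
\eta m^2\le|p_A(\omega)-p_A(\omega')|\le\ell_A-\eta m^2.
\end{equation}
Links are preserved by $N$, and by $G$ if the colouring is translated as well. Call two walls \emph{equivalent} if they are related by a sequence of links and elements of $N$.

\smallskip
\emph{Step 2: chains.} A \emph{chain} is a sequence $\omega_0,A_1,\omega_1,\dots,A_k,\omega_k$, with $k\ge0$, in which $\omega_{i-1}$ and $\omega_i$ are $A_i$-linked and $A_i\ne A_{i+1}$. If $x$ lies on $\omega_0$ and $y$ lies on $\omega_k$, then:
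\begin{itemize}
\item[(a)] $p_{A_i}(x)=p_{A_i}(\omega_{i-1})+O(m)$ and $p_{A_i}(y)=p_{A_i}(\omega_i)+O(m)$ for each $i$;
\item[(b)] any geodesic $[x,y]$ contains points $x=y_0,x_1,y_1,\dots,x_k,y_k,x_{k+1}=y$ such that $[x_i,y_i]$ is the subsegment following $A_i$, while $y_i$ and $x_{i+1}$ are within $O(m)$ of $W_{\omega_i}$;
\item[(c)] $d_A(x,y)=O(m)$ for every relator axis $A$ outside the chain.
\end{itemize}
The constants do not depend on $k$.

The first formula in (a) holds for $i=1$ by Lemma \ref{pieces}. Assume it for $i$. The wall $\omega_i$ meets both $A_i$ and $A_{i+1}$, so each of these axes projects to the other within $O(m)$ of the position of $\omega_i$. By \eqref{gap}, $p_{A_i}(x)$ is far from $p_{A_i}(A_{i+1})$. Then (H2) gives the formula for $i+1$, with no accumulation of errors. The second formula is symmetric, and (b) follows from (a) and (H1).

For (c), consider the subsegment of $[x,y]$ following $A$. It overlaps each of the long segments $[x_i,y_i]$ in length $O(m)$. After trimming $O(m)$ from its ends it misses all of them, and so lies in a single segment $[y_i,x_{i+1}]$. Its length is then $O(m)$, by (b) and Lemma \ref{pieces}.

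Call a pair $x,y$ \emph{reduced} if $d_A(x,y)\le0.9\,\ell_A$ for all relator axes $A$. We claim:
\begin{itemize}
\item[(d)] if $x,y$ is a reduced pair lying on equivalent walls $\omega,\omega'$, then there is a chain from $\omega$ to $\omega'$.
\end{itemize}
Some sequence of links leads from $\omega$ to $h\omega'$ with $h\in N$. Two consecutive links over the same axis $A$ lead from a wall to its image under $1$ or $r_A^{\pm1}$, so they can be removed by translating the rest of the sequence. Thus there is a chain from $\omega$ to some $h\omega'$. Choose it with $d(y,hy)$ minimal, and suppose that $h\ne1$.

Theorem \ref{sc} gives an axis $A$ with $d_A(y,hy)\ge\ell_A-o(m^2)$. Since $x,y$ is reduced, (c) shows that $A=A_i$ for some $i$. By (a) and \eqref{gap}, $p_A(x)$ lies between $p_A(y)$ and $p_A(hy)$. Let $r=r_A^{\pm1}$ take $\omega_i$ to the other partner of $\omega_{i-1}$. Applying $r$ to the chain from $\omega_i$ onwards gives a chain from $\omega$ to $rh\omega'$. Now $r$ moves $p_A(hy)$ by $\ell_A+O(1)$ towards $p_A(y)$, so (H1) and (H3) give
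\[
d(y,rhy)\le d(y,hy)-\ell_A+o(m^2).
\]
This contradiction proves (d). Taking $x=y$ and using (a), we see that distinct equivalent walls have no vertex in common.

\smallskip
\emph{Step 3: the new walls.} The union $W$ of an equivalence class is a disjoint union of walls, hence an $N$-invariant wall of $G$. The parity with which a path from $x$ to $hx$ traverses $W$ does not depend on $x$, and it defines a homomorphism $N\to\Z/2\Z$.

To evaluate this homomorphism at $r_A$, use one period of an $r_A$-periodic path along $A$. The value is the parity of the number of $\langle r_A\rangle$-orbits of walls in the class that cross $A$. These orbits are finite in number and are paired by the links. So the homomorphism vanishes, and $W$ descends to a wall of $\bar G$.

Now let $\chi$ vary, and let $\bar\Omega$ be the set of all equivalence classes in $\Omega\times\mathcal K$. The equivalence relation is generated by countably many measure preserving partial bijections. The sets $\{\omega:e\in W_\omega\}\times\mathcal K$ cover the space, and each meets each class at most once. Therefore $\bar\Omega$ is a standard non-atomic measure space, and the quotient map preserves measure on every measurable set on which it is injective. The action of $G$ descends to a measure preserving action of $\bar G$, and (W1) holds.

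A geodesic between two vertices of a new wall lifts to a minimal path. Its ends form a reduced pair by \eqref{half}. By (d), (b) and (W2) for $G$, it lies within $O(m^2)$ of the wall. This is (W2) for $\bar G$.

\smallskip
\emph{Step 4: the lower bounds.} Let $[1,g]$ be minimal, and let $J_A$ be the interval between $p_A(1)$ and $p_A(g)$. Call $A$ \emph{heavy} if $|J_A|\ge\frac12\eta m^2$. The number $\nu$ of heavy axes is finite by Lemma \ref{pieces}. Call $(\omega,\chi)$ \emph{good} if $\omega$ separates $1$ from $g$ and no other wall equivalent to $\omega$ meets $[1,g]$. Distinct good pairs give distinct points of $\bar\Omega$ separating $1$ from $\bar g$. So $\bar\psi(\bar g)$ is at least the measure of the set of good pairs.

If a separating wall is not good, then by (d) it starts a chain with $k\ge1$ between two points of $[1,g]$. By (a), the first axis $A$ of this chain is heavy, and the wall crosses it within $O(m)$ of $J_A$. Hence \eqref{half} and \eqref{mass} give
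\begin{equation}\label{first}
\bar\psi(\bar g)\ge\psi(g)-O(m^2)\,\nu.
\end{equation}

Next let $A$ be heavy and of colour $0$. By \eqref{half} and \eqref{mass}, both $\mu_A(J_A)$ and $\lambda_A-\mu_A(J_A)$ are at least a positive multiple of $m^2$. Consider the walls whose coordinate $\theta_A$ is near the middle of the interval corresponding to $J_A$. By \eqref{theta} and \eqref{angle}, for a constant $c>0$ we obtain a set of walls of measure $cm^2$ with two properties. Each lies at least $cm^2$ inside $J_A$, and its two partners lie at least $cm^2$ outside $J_A$.

Such a wall $\omega$ separates $1$ from $g$, since these points can be joined to the two ends of $A$ by paths whose projections miss $p_A(W_\omega)$. It meets $[1,g]$ only deep inside the subsegment following $A$. So the sets of walls chosen for different heavy axes are disjoint.

Suppose that $\omega$ is not good, and let $A_1$ be the first axis of a chain as above. If $A_1=A$, then by (a) some point of $[1,g]$ projects far outside $J_A$, which is impossible. If $A_1\ne A$, then by (b) a long subsegment of $[1,g]$ following $A_1$ begins within $O(m)$ of $W_\omega$. It therefore begins deep inside the subsegment following $A$, contrary to Lemma \ref{pieces}. So $\omega$ is good. Each axis has colour $0$ with probability $\frac12$, and thus
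\begin{equation}\label{second}
\bar\psi(\bar g)\ge\tfrac12cm^2\nu.
\end{equation}
Together, \eqref{first} and \eqref{second} bound $\bar\psi(\bar g)$ below by a positive multiple of $\psi(g)$, which gives (W4). The inequality in the statement follows from \eqref{first} if $\nu=0$, and from \eqref{second} otherwise.

\smallskip
\emph{Step 5: condition (W3).} Fix a large $m$. It suffices to consider a periodic geodesic line in $\bar G$. Its lift $\gamma$ is minimal and is translated by some $g\in G$ with $\bar g\ne1$. Suppose that the new walls have unbounded projections to this line. By (W2) for $\bar G$, there is an integer $D$ with the following property: for suitable colourings, there are vertices $x,y$ on equivalent walls of $G$ with
\[
d(x,\gamma)+d(y,\gamma)\le D
\]
and with $d(x,y)$ arbitrarily large. Take the least such $D$.

We claim that these pairs are reduced once $d(x,y)$ is large. Suppose that $d_A(x,y)>0.9\,\ell_A$, and let $J$ be the interval spanned by $p_A(\gamma)$. Its length is at most $\frac12\ell_A+O(1)$. So $A$ cannot pass within $D+O(1)$ of both $x$ and $y$, and by (H1) we may assume that $p_A(y)$ is within $O(1)$ of $J$. The distance $t$ from $p_A(x)$ to $J$ is then at least $0.4\,\ell_A-O(1)$. For the appropriate $r=r_A^{\pm1}$, (H1) and (H3) give
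\begin{align*}
d(x,\gamma)&=d(x,A)+t+d(A,\gamma)+O(1),\\
d(rx,\gamma)&\le d(x,A)+\max\{t-\ell_A,\,0.1\,\ell_A\}+d(A,\gamma)+O(1).
\end{align*}
Thus $rx$ is closer to $\gamma$ than $x$ is. It lies on an equivalent wall, and $d(x,rx)\le2D+\ell_A+O(1)$. For large $d(x,y)$ this contradicts the choice of $D$, and the claim follows.

By (d), the walls through $x$ and $y$ are joined by a chain. There are two cases.

Suppose first that $\diam p_B(\gamma)\ge\frac12\eta m^2$ for some relator axis $B$. Then $[x,y]$ follows $g^jB$ for all $j$ in an interval whose length tends to infinity with $d(x,y)$. Moreover, for these $j$ the points $x$ and $y$ project within $O(1)$ of the two ends of $p_{g^jB}(\gamma)$. By (c), all these axes belong to the chain. By (a) and \eqref{theta}, the ratio \eqref{angle} for the link over $g^jB$ is independent of $j$ up to $O(1/m)$. So these axes all have the same colour. Writing $B=hA_r$, we obtain arbitrarily long monochromatic progressions with step $\bar h^{-1}\bar g\bar h$. This contradicts Lemma \ref{colour}.

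If there is no such $B$, then each segment $[x_i,y_i]$ in (b) lies within $O(D+m^2)$ of $x$ or of $y$. One segment $[y_i,x_{i+1}]$ therefore contains the whole middle part of $[x,y]$. The old wall $\omega_i$ then has a projection to $\gamma$ of diameter at least $d(x,y)-O(D+m^2)$. This contradicts (W3) for $G$.
\end{proof}

The large number of relators has not been used so far. Its purpose is to force fixed points, as it does for random groups (compare \cite{DM}).

\begin{prop}\label{fixed}
Let $\G$ be a non-amenable quotient of $F$ whose proper subgroups are cyclic, with $\tau(g)>0$ for all $g\ne1$. Suppose that for infinitely many $m$ there are elements $a_1,a_2\in B_m$ and positive words $w_{s,u}$ of length $m^2$ in them such that:
\begin{enumerate}
\item $su=uw_{s,u}$ in $\G$ for all $(s,u)\in S\times U$;
\item for each $s\in S$ and $0\le i<m^2$, the elements $z_{u,i}$, $u\in U$, are distinct in $\G$.
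\end{enumerate}
Then $\G$ has the fixed point property on every space $V$ in parts (2) and (3) of Theorem \ref{main}.
\end{prop}

\begin{proof}
Every surjective linear isometry of $V$ permutes the basis vectors up to sign, see \cite{La} and \cite[\S9.8]{Ro}. So the linear part $\pi$ of an action comes with an action of $\G$ on the set of coordinates, and $\pi$ acts on all sequences by the same formula. The group $\G$ is perfect, since a proper subgroup of finite index would make it virtually cyclic. Hence the affine action is trivial in each fixed coordinate, and we discard these coordinates. Let $I$ be the set of the remaining ones. Their stabilizers are cyclic.

We first show that for $f\in c_0(I)$,
\begin{equation}\label{sobolev}
\|f\|_V\le C\sum_{h\in B_T}\|\pi(h)f-f\|_V,
\end{equation}
with $C$ and $T$ depending only on $V$ and $\G$. This includes the statement that $f\in V$ if all the vectors on the right are in $V$.

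Because the stabilizers are amenable, $M$ has norm at most $\rho=\rho(\G)<1$ on $\ell_2(I)$. For finite $Y\subset I$,
\[
|Y|=\langle M^T1_Y,1_{B_TY}\rangle\le\rho^T|Y|^{1/2}|B_TY|^{1/2}.
\]
Fix $T$ so that this gives $|B_TY|\ge3|Y|$. Put $v=\sum_{h\in B_T}|\pi(h)f-f|$, and let $f^*,v^*$ be the decreasing rearrangements of $|f|$ and $v$. Let $Y$ consist of the $n$ largest coordinates of $|f|$. Every $x\in B_TY$ satisfies $f^*(n)\le|f(x)|+v(x)$. Among these points, of which there are at least $3n$, one has both $|f(x)|\le f^*(2n)$ and $v(x)\le v^*(n)$. Iterating, we get
\[
f^*(n)\le\sum_{j\ge0}v^*(2^jn).
\]
The sequence $v^*$ dominates a sum of $k$ disjoint copies of $(v^*(kn))_n$. Hence $\|(v^*(kn))_n\|_V\le Ck^{-1/q}\|v\|_V$, where $q$ is a finite cotype of $V$, or $q=p$ if $V=\ell_p$. This proves \eqref{sobolev}. The same proof gives \eqref{sobolev} in every $\ell_t$, including $\ell_2$. We also see that $v^*(k)\le Ck^{-1/q}\|v\|_V$ for all $v\in V$, so $V\subset\ell_t$ for some finite $t\ge1$.

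Restrict the cocycle $b$ to one orbit $I_0\subset I$. Until the last paragraph, constants may depend on $b$ and $I_0$. Take $m$ as in the statement and put $f_m=2^{-m}\sum_{u\in U}b(u)$. Applying $b$ to the relations $su=uw_{s,u}$ and averaging over $u$ gives
\[
s\cdot f_m-f_m=\sum_{i=0}^{m^2-1}v_i,\qquad v_i=2^{-m}\sum_{u\in U}\pi(z_{u,i})\,b(c_{u,i}),
\]
where $c_{u,i}$ is letter number $i+1$ of $w_{s,u}$. Put $\xi=|b(a_1)|+|b(a_2)|$. Then $\|v_i\|_t\le\|\xi\|_t=O(m)$.

The stabilizers of the points of $I_0$ are conjugate to a single cyclic group $\langle g\rangle$. A conjugate of $g^j$ has length at least $|j|\tau(g)$, and $|z_{u,i}|\le3m^3$. So for each $x\in I_0$ the map $u\mapsto z_{u,i}^{-1}x$ is at most $O(m^3)$-to-one. By Jensen's inequality,
\[
|v_i(x)|^t\le2^{-m}\sum_{u\in U}\xi(z_{u,i}^{-1}x)^t=O(m^{3+t}2^{-m}).
\]
Since $\|v_i\|_{2t}^2\le\|v_i\|_t\|v_i\|_\infty$, it follows that $\|s\cdot f_m-f_m\|_{2t}\to0$ for both $s\in S$. By \eqref{sobolev} in $\ell_{2t}$, the sequence $f_m$ is Cauchy. Its limit is a fixed point in $\ell_{2t}(I_0)$.

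Let $f$ be the sequence made up of these fixed points, one for each orbit. Then $\pi(h)f-f=-b(h)$. Apply \eqref{sobolev} in $\ell_t$ on each orbit and sum the $t$-th powers. This shows that $f\in\ell_t(I)\subset c_0(I)$. One more application of \eqref{sobolev} gives $f\in V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Enumerate the pairs of elements of $F$. We construct torsion-free hyperbolic groups
\[
F=G_1\twoheadrightarrow G_2\twoheadrightarrow\cdots
\]
with $\rho(G_k)<0.9$, together with wall systems with functions $\psi_k$ and integers $R_k,m_k$. Start with the wall system on $F$ described above and $R_0=m_0=0$.

Given $G_k$, choose $R_k>\max\{R_{k-1},6m_{k-1}^3\}$ so that $\psi_k\ge k$ outside $B_{R_k}$. If the $k$-th pair does not commute in $G_k$, let $H$ be the subgroup that it generates. Otherwise let $H=G_k$. Take $E=\langle a_1,a_2\rangle\le H$ from Lemma \ref{free}. Choose $m=m_k\ge\max\{k,|a_1|,|a_2|\}$ so large that Theorem \ref{sc} and Proposition \ref{walls} apply, that $\rho(\bar G)<0.9$, and that Lemma \ref{quotient} holds for all non-trivial $g\in B_{R_k}$. Put $G_{k+1}=\bar G$. Let $\G$ be the direct limit.

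Let $1\ne g\in G_k$ have length at most $R_k$. By Lemma \ref{quotient}(1), its powers keep their lengths in $\G$, and its centralizer maps onto the centralizer of its image. So every non-trivial element of $\G$ has $\tau>0$ and a cyclic centralizer. In particular $\G$ is torsion-free. Also, the ball of radius $R_k/2$ in $G_k$ embeds in $\G$. Testing $M$ on finitely supported functions gives $\rho(\G)\le0.9$, so $\G$ is non-amenable.

Since $E$ maps onto $\bar G$ at every stage, any two non-commuting elements generate $\G$. Hence proper subgroups are abelian, and therefore cyclic. A non-trivial proper normal subgroup would be infinite cyclic, with a cyclic centralizer of index at most two. This is impossible in a non-amenable group. So $\G$ is a torsion-free Tarski monster.

(1) By Proposition \ref{walls} and induction on $j$, for all $j\ge k$ we have $\psi_j\ge k$ outside the ball of radius $R_k$ in $G_j$. Regard the $\psi_j$ as functions on $F$. They are bounded by the word length, so a subsequence converges pointwise. The limit descends to a conditionally negative definite function on $\G$ which is at least $k$ outside $B_{R_k}$. Thus $\G$ is a-T-menable.

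(2) and (3). The elements $z_{u,i}$ of stage $k$ have length at most $3m_k^3<R_{k+1}/2$, so Lemma \ref{quotient}(3) remains true in $\G$. Proposition \ref{fixed} applies.
\end{proof}

Finite cotype cannot be omitted from part (3). Following Brown and Guentner \cite{BG}, put $f_n(x)=n^{-1/2}\max\{n-|x|,0\}$. Then $b(g)=(gf_n-f_n)_n$ defines a proper action on $c_0$ for any finitely generated group. Our group is not finitely presented, since otherwise it would be one of the hyperbolic groups $G_k$. We do not know whether an infinite, finitely presented group can satisfy both (1) and (2).

\begin{thebibliography}{99}

\bibitem{AO} G. Arzhantseva, D. Osajda, Infinitely presented small cancellation groups have the Haagerup property, J. Topol. Anal. 7 (2015).

\bibitem{BCV} M.E.B. Bekka, P.-A. Cherix, A. Valette, Proper affine isometric actions of amenable groups, in: Novikov Conjectures, Index Theorems and Rigidity, Vol. 2, London Math. Soc. Lecture Note Ser. 227, 1995.

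\bibitem{BO} B. Bekka, B. Olivier, On groups with property $(T_{\ell_p})$, J. Funct. Anal. 267 (2014).

\bibitem{BG} N. Brown, E. Guentner, Uniform embeddings of bounded geometry spaces into reflexive Banach space, Proc. Amer. Math. Soc. 133 (2005).

\bibitem{Ch} C. Champetier, Cocroissance des groupes \`a petite simplification, Bull. London Math. Soc. 25 (1993).

\bibitem{CDH} I. Chatterji, C. Dru\c{t}u, F. Haglund, Kazhdan and Haagerup properties from the median viewpoint, Adv. Math. 225 (2010).

\bibitem{CMV} P.-A. Cherix, F. Martin, A. Valette, Spaces with measured walls, the Haagerup property and property (T), Ergodic Theory Dynam. Systems 24 (2004).

\bibitem{Co} Y. Cornulier, Irreducible lattices, invariant means, and commensurating actions, Math. Z. 279 (2015).

\bibitem{Cz} A. Czuro\'n, Property $F\ell_q$ implies property $F\ell_p$ for $1<p<q<\infty$, Adv. Math. 307 (2017).

\bibitem{De} T. Delzant, Sous-groupes distingu\'es et quotients des groupes hyperboliques, Duke Math. J. 83 (1996).

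\bibitem{DM} C. Dru\c{t}u, J.M. Mackay, Random groups, random graphs and eigenvalues of $p$-Laplacians, Adv. Math. 341 (2019).

\bibitem{FW} D. Futer, D.T. Wise, Cubulating random quotients of hyperbolic cubulated groups, Trans. Amer. Math. Soc. Ser. B 11 (2024).

\bibitem{Gr} M. Gromov, Asymptotic invariants of infinite groups, London Math. Soc. Lecture Note Ser. 182, 1993.

\bibitem{HK} N. Higson, G. Kasparov, $E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space, Invent. Math. 144 (2001).

\bibitem{Ka} I. Kapovich, A non-quasiconvexity embedding theorem for hyperbolic groups, Math. Proc. Cambridge Philos. Soc. 127 (1999).

\bibitem{La} J. Lamperti, On the isometries of certain function-spaces, Pacific J. Math. 8 (1958).

\bibitem{LN} R. Lyons, F. Nazarov, Perfect matchings as IID factors on non-amenable groups, European J. Combin. 32 (2011).

\bibitem{MS} A. Marrakchi, M. de la Salle, Isometric actions on $L_p$-spaces: dependence on the value of $p$, Compos. Math. 159 (2023).

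\bibitem{No} P.W. Nowak, Group actions on Banach spaces and a geometric characterization of a-T-menability, Topology Appl. 153 (2006).

\bibitem{Ol79} A.Yu. Olshanskii, An infinite simple Noetherian group without torsion, Izv. Akad. Nauk SSSR Ser. Mat. 43 (1979).

\bibitem{Ol93} A.Yu. Olshanskii, On residualing homomorphisms and $G$-subgroups of hyperbolic groups, Internat. J. Algebra Comput. 3 (1993).

\bibitem{Ro} S. Rolewicz, Metric Linear Spaces, second edition, Reidel, 1985.

\bibitem{Wi} D.T. Wise, Cubulating small cancellation groups, Geom. Funct. Anal. 14 (2004).

\bibitem{Yu} G. Yu, Hyperbolic groups admit proper affine isometric actions on $l^p$-spaces, Geom. Funct. Anal. 15 (2005).

\end{thebibliography}

\end{document}
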